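# The Positive Fundamental Group of $\mathrm{Cont}(S^{2n-1})$ and the Stable Homotopy Groups of Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive loops of contactomorphisms of the standard sphere up to homotopy through positive loops. A positive loop on $S^{2n-1}$ that is homotopic to a linear loop of Maslov index $k$ has an invariant in the stable homotopy group $\pi^s_{2(n-k)}$. Every element of every even stem occurs, and the invariant is complete after stabilization. In particular, for each $n\ge 2$ the homotopy class of the Hopf loop contains infinitely many positive homotopy classes.

## 1 Introduction

Let $G_n$ be the identity component of the contactomorphism group of the standard sphere $S^{2n-1}$. We regard its elements as symplectomorphisms of $\mathbf C^n\setminus\{0\}$ that commute with positive dilations. A smooth path $\varphi_t$ in $G_n$ satisfies
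$$\varphi_t'=i\nabla H_t\circ\varphi_t$$
for a unique Hamiltonian $H_t$ that is homogeneous of degree two. The path is *positive* if $H_t>0$. The basic example is the Hopf loop $R_t=e^{it}$, $0\le t\le 2\pi$. Quadratic Hamiltonians give the positive paths of Krein theory in $\mathrm{Sp}(2n)\subset G_n$.

Lalonde and McDuff [LM] introduced the semigroup $\pi_{1,pos}$ of positive loops based at $I$, taken modulo homotopy through positive loops. They asked whether it injects into $\pi_1$ for $\mathrm{Sp}(2n)$. Slimowitz [Sl] for $n\le2$, and Wang and Zhou [WZ] for all $n$, state that it does.

Positivity has since become a basic notion for contactomorphism groups through the work of Eliashberg and Polterovich [EP]. Eliashberg, Kim and Polterovich [EKP] found contractible positive loops in $G_n$ for $n\ge2$ and related them to contact squeezing. They also defined the semigroup of positive homotopy classes of positive paths [EKP, §6.3]. Hernández-Corbato and Martínez-Aguinaga [HM] showed that, when contractible positive loops exist, the homotopy groups of the loop space embed in those of the space of positive loops. Hedicke and Shelukhin [HS, Question 4.9] ask whether the contractible positive loops given by different constructions are positively homotopic. I know of no earlier invariant that separates homotopic positive loops of contactomorphisms.

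This paper constructs such an invariant. Let $\mathcal P_{n,k}$ be the set of positive loops in $G_n$ that are homotopic to a linear loop of Maslov index $k$, normalized so that the Hopf loop has index $n$. We define
$$\sigma:\mathcal P_{n,k}\to\pi^s_{2(n-k)},$$
constant on positive homotopy classes, and prove two results about it.

* **Realization** (Theorem 3.2 and Corollary 3.3). If $k\le n\le 2k-2$, then $\sigma$ is onto. Hence $\pi_{1,pos}(G_n)\to\pi_1(G_n)$ has an infinite fiber for every $n\geq2$, and likewise for standard lens spaces.
* **Completeness** (Theorem 4.2). For all $n$ and $k$, two loops in $\mathcal P_{n,k}$ have the same invariant if and only if they become positively homotopic after stabilization by the Hopf loop in sufficiently many new variables.

Thus the stable positive homotopy classes are exactly the elements of the even stable stems. One of our examples is linear, and it shows as a by-product that the statements of [Sl] and [WZ] fail in Maslov index $n$ (Remark 3.5). We do not obtain an unstable classification, and we do not determine the image of $\sigma$ when $n>2k-2$.

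The invariant is built from Givental's homogeneous generating functions [Gi], in the broken geodesic form of Chaperon [Ch] and Théret [Th]. It is analogous to the Bauer–Furuta invariant [BF]. For stable homotopy types attached to generating families, see [TT]. The ideas of displacing the zero set of a non-negative Hamiltonian, and of conjugating by indefinite unitary maps, come from [EKP].

The main difficulty is completeness. We show that after stabilization a loop needs to be positive only at its fixed points. This turns the problem into one about paths of functions, which general position solves.

## 2 Generating Functions and Continuation Lemmas

Throughout, $W$ is a Hermitian vector space with real inner product $\langle\,,\rangle$, symplectic form $\omega(x,y)=\langle ix,y\rangle$ and unit sphere $S(W)$. Functions on $W$ are homogeneous of degree two and maps are homogeneous of degree one. "Smooth" means smooth away from the origin, and the origin is never counted as a fixed or critical point.

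If $\varphi_t$ and $\psi_t$ have Hamiltonians $H$ and $K$, then $\varphi_t\psi_t$ has Hamiltonian $H+K\circ\varphi_t^{-1}$. In particular, multiplication by a constant map preserves positivity. A free positive homotopy between based loops therefore yields a based one.

A function $F$ *generates* the map $g_F$ given by
$$g_F\big(m-\tfrac i2\nabla F(m)\big)=m+\tfrac i2\nabla F(m).$$
Here $m$ is the midpoint of $x$ and $g_F(x)$. The map is well defined when $F$ is a Hermitian form plus a function whose gradient has Lipschitz constant less than $2$. Every symplectomorphism $C^1$-close to $I$ has a unique generating function, and $R_\alpha$ is generated by $\tan(\alpha/2)|m|^2$. The Hamilton–Jacobi equation says that the Hamiltonian of a path $g_{F_t}$ satisfies
$$H_t(g_{F_t}(x))=\partial_tF_t(m).\tag{1}$$

Let $M$ be odd, and let $T(y_1,\dots,y_M)=(y_M,y_1,\dots,y_{M-1})$ act on $(\mathbf C^n)^M$. For $|l|<M/2$, the $l$-th *mode* is the eigenspace of $T^{-1}$ with eigenvalue $e^{2\pi il/M}$. Writing $m^{(l)}$ for the components of $m$, we have $T^{-1}=g_B$ with
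$$B(m)=\sum_l\tan(\pi l/M)\,|m^{(l)}|^2=2\sum_{a<b}(-1)^{a+b}\omega(m_b,m_a).$$
The second expression follows from $(1+T)^{-1}=\frac12\sum_{a=0}^{M-1}(-T)^a$.

Given *steps* $g_j=g_{F_j}$, $1\le j\le M$, close to $I$, put
$$f(m)=\sum_jF_j(m_j)-B(m).\tag{2}$$
Critical points of $f$ correspond to fixed points of $T(g_1\times\dots\times g_M)$, and hence to fixed points of $g_M\cdots g_1$. Suppose the steps depend on $t$. By (1), the value of $\partial_tf$ at a critical point is the Hamiltonian of $g_M\cdots g_1$ at the corresponding fixed point.

**Definition 2.1.** A path of maps is *admissible* if its endpoints are linear without eigenvalue $1$ and its Hamiltonian is positive at every fixed point. A path of functions $f_t$ is *admissible* if its endpoints are non-degenerate quadratic forms and $\partial_tf_t>0$ at every critical point. We always assume that $\nabla f_t$ is uniformly Lipschitz and that $\partial_t f_t$ is continuous.

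Let $f_t$, $0\le t\le1$, be admissible with Hermitian endpoints, and let $W_0,W_1$ be the positive eigenspaces of $f_0,f_1$. A *trace* is a continuous family of maps $e_t:S(W_0)\to\{f_t>0\}$ such that $e_0$ is homotopic in $\{f_0>0\}$ to the inclusion.

**Lemma 2.2.** *Traces exist. The homotopy class of the continuation map $e_1:S(W_0)\to\{f_1>0\}\simeq S(W_1)$ does not depend on the trace.*

**Proof:** By compactness, $\partial_tf_t+C|\nabla f_t|^2>0$ for large $C$. Let $h_t$ be the flow of $C\nabla f_t$. Then $f_t\circ h_t$ is increasing, so $h_t|_{S(W_0)}$ is a trace. For any trace $e_t$, the family $h_t^{-1}e_t$ lies in $\{f_1\circ h_1>0\}$. Hence $e_1\simeq h_1e_0$ in $\{f_1>0\}$. $\Box$

Give both spheres their complex orientations, and let $c(f)$ be the stable class of $e_1$. Being a trace is an open condition, so $c(f)$ is locally constant among admissible paths with Hermitian endpoints. Adding a fixed non-degenerate Hermitian form in new variables does not change $c(f)$, because we may join a trace with the identity of a sphere.

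**Definition 2.3.** A *framing* of a based loop $\varphi$ is a smooth map $\Gamma:[0,1]\times[0,2\pi]\to G_n$ such that $\Gamma(0,t)=\Gamma(s,0)=I$, $\Gamma(1,t)=\varphi_t$, and $U_s=\Gamma(s,2\pi)$ is a loop of unitary matrices.

A framing exists exactly when $\varphi$ is homotopic to a linear loop. The winding number $k$ of $\det U_s$ is the Maslov index of the linear loop $d\varphi_t(x)$, so it depends only on $\varphi$.

Let $\varphi\in\mathcal P_{n,k}$ be framed by $\Gamma$. For small $\eta>0$ set
$$\Gamma^\eta(s,t)=R_{\eta s(1-t/\pi)}\Gamma(s,t).$$
The top edge $\varphi^\eta_t=\Gamma^\eta(1,t)$ is a positive path from $R_\eta$ to $R_{-\eta}$. Choose a fine subdivision $0=s_0\le\dots\le s_M=1$ and take the steps
$$g_j(t)=\Gamma^\eta(s_j,t)\,\Gamma^\eta(s_{j-1},t)^{-1}.$$
Then (2) is an admissible path $f_t$ with Hermitian endpoints.

For $s_j=j/M$, the positive space of $f_0$ is the sum $E$ of the modes $l\le0$, which has complex dimension $n(M+1)/2$. The positive space of $f_{2\pi}$ has dimension $n(M-1)/2+k$, as one sees by deforming $U_s$ to $\mathrm{diag}(e^{2\pi iks},1,\dots,1)$. We define
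$$\sigma(\varphi)=c(f)\in\pi^s_{2(n-k)}.$$

The following lemma, proved in Section 5, removes the dependence on the framing.

**Lemma 2.4.** *Let $\varphi^r$ be a homotopy of based loops, not necessarily positive, with $\varphi^0$ and $\varphi^1$ unitary. Let $f^r_\eta$ be the function (2) for the steps of $s\mapsto R_{-\eta s}\varphi^r_{2\pi s}$. For $M$ large and $\eta$ small, the continuation map of $r\mapsto f^r_\eta$ has degree $+1$.*

**Proposition 2.5.** *The class $\sigma(\varphi)$ depends only on the positive homotopy class of $\varphi$. In computing it, we may replace $\Gamma^\eta$ by any square with bottom edge $I$ and sides of the same form, provided that its top edge is homotopic to $\varphi^\eta$ through admissible paths with fixed endpoints.*

**Proof:** A homotopy $\gamma^r$ of the top edge of a square $\Delta$ lifts to the homotopy $\gamma^{rs}_t(\gamma^0_t)^{-1}\Delta(s,t)$ of the square. Since $c$ is locally constant, it is unchanged by the stated homotopies, by varying $\eta$, and by moving the points $s_j$.

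Appending two identity steps, with variables $m'$ and $m''$, adds $2\omega(m'+w,m''+w)$ to $B$, where $w=\sum_a(-1)^am_a$. After a complex linear change of variables, this is a non-degenerate Hermitian form in new variables. So the choice of $M$ does not matter.

Finally, write a second framing as $\Gamma'=\Gamma D$. Then $\Gamma'$ is homotopic to the square obtained by running first through $\Gamma(s,t)$ and then through $U_sD(s,t)$. The second part has constant top edge and is a homotopy between unitary loops. By Lemma 2.4 it does not change $c$. $\Box$

For the Hopf loop we may take $\Gamma(s,t)=R_{st}$. The positive space is then $E$ at all times, so $\sigma(R)=1$.

## 3 The Positive Fundamental Group of $G_n$

Let $n,k\ge2$, and write points of $\mathbf C^n=\mathbf C\times\mathbf C^{n-1}$ as $(u,v)$. The loop $\rho_t(u,v)=(e^{it}u,v)$ has the non-negative Hamiltonian $\frac12|u|^2$, which vanishes on $V=\{u=0\}$. We multiply $k$ conjugates of $\rho$ whose zero sets have no common point other than $0$.

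Take a smooth map
$$q=(q_1,\dots,q_{k-1}):S^{2n-3}\to S^{2k-3}\subset\mathbf C^{k-1}$$
and extend it homogeneously to $\mathbf C^{n-1}$. Put $c_1=0$ and $c_{j+1}=c_j+q_j$. Let $\chi$ be a cutoff function of degree zero that equals $1$ near $\{u=0\}$ and $0$ near $\{v=0\}$. Let $h_j$ be the time $\delta$ map of the Hamiltonian $\chi\cdot\langle u,-ic_j(v)\rangle$. Then
$$h_j(0,v)=(\delta c_j(v),v)+O(\delta^2|v|).$$
Define
$$\psi^\delta_t=(h_1\rho_th_1^{-1})\cdots(h_k\rho_th_k^{-1}).$$

**Lemma 3.1.** *For small $\delta>0$, the loop $\psi^\delta$ belongs to $\mathcal P_{n,k}$.*

**Proof:** Letting $\delta\to0$ gives a homotopy to $\rho_{kt}$. The Hamiltonian of $\psi^\delta$ is a sum of $k$ non-negative terms. Suppose they all vanish at $x=(u,v)\ne0$. The first term gives $x\in h_1V$, so the first factor fixes $x$. The second term then gives $x\in h_2V$, and so on. Hence $u=\delta c_j(v)+O(\delta^2|v|)$ for every $j$. For small $\delta$ this contradicts $|q(v)|=|v|$. $\Box$

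**Theorem 3.2.** *For small $\delta>0$, the invariant $\sigma(\psi^\delta)$ is the stable class of $q$.*

**Proof:** Fix a large odd $M$, depending only on $k$, and put $s_j=j/M$. Let $f^\delta_\eta$ be the function (2) for the steps of $R_{-\eta s}\psi^\delta_{2\pi s}$, and write $f^\delta=f^\delta_0$. The Hermitian form $f^0$ splits $(\mathbf C^n)^M$ as $P^+\oplus Z\oplus P^-$, where:

* the kernel $Z$ consists of the mode $l=k$ of $u$ and the mode $l=0$ of $v$;
* the positive space $P^+$ consists of the modes $l<k$ of $u$ and $l<0$ of $v$.

*A map that does not vanish on $\{f^\delta_\eta>0\}$.* Since $\psi^\delta$ is a loop, each $x\in\mathbf C^n$ gives a critical point $z_\delta(x)$ of $f^\delta$. Its entries are the midpoints of the polygon with vertices $\psi^\delta_{2\pi s_j}(x)$. The map $z_0$ is a linear isomorphism onto $Z$, and $z_\delta-z_0$ has Lipschitz constant $O(\delta)$. So the critical points form the graph of a map $\zeta_\delta:Z\to P^+\oplus P^-$, and $\zeta_0=0$.

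By homogeneity, $f^\delta$ vanishes at its critical points. The gradient of $f^\delta-f^0$ has Lipschitz constant $O(\delta)$. Hence, for $\kappa\in Z$ and $w\in P^-$,
$$f^\delta(\kappa+\zeta_\delta(\kappa)+w)\le f^0(w)+O(\delta)|w|^2\le0.$$

We also have $f^\delta_\eta\le f^\delta$. Indeed, by (1) the $\eta$-derivative of the $j$-th generating function is $\frac12(s_{j-1}|x|^2-s_j|y|^2)$, where $y$ is the image of $x$ under the $j$-th step. This is negative because $|y|=(1+O(\delta))|x|$. It follows that
$$\Pi_\delta(m)=m_{P^+}-\zeta_\delta(m_Z)_{P^+}$$
does not vanish on $\{f^\delta_\eta>0\}$. The same holds for every smaller value of $\delta$.

*A trace.* By Proposition 2.5 we may compute $\sigma$ with a square made of two stages.

The first stage is $R_{\eta s(1-t/\pi)}\psi^\delta_{st}$ for $0\le t\le2\pi$. For small $\eta$ this is a positive path in $s$, so all the $F_j$ are positive by (1). Since $B\le0$ on $E$, the inclusion of $S(E)$ is a constant trace for this stage.

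The second stage is $R_{-\eta s}\psi^{\delta'}_{2\pi s}$, with $\delta'$ decreasing from $\delta$ to $0$. Extend the trace over it and compose with $\Pi_{\delta'}$. Since $\Pi_0$ is the projection to $P^+$, this shows that $\sigma(\psi^\delta)$ is the class of
$$\Pi_\delta:S(E)\to P^+\setminus\{0\}.$$

*The computation.* Write $E=E'\oplus\mathbf C^{n-1}$, where the last summand is the mode $l=0$ of $v$. Then $P^+=E'\oplus Y$, where $Y$ consists of the modes $1\le l\le k-1$ of $u$. We have
$$\Pi_\delta(e,v)=\big(e-\zeta_\delta(v)_{E'},\,-\zeta_\delta(v)_Y\big).$$
With $z=e^{it}$, the $u$-component of $\partial_\delta\psi^\delta_t(0,v)$ at $\delta=0$ is
$$(1-z)\sum_{j=1}^kz^{j-1}c_j(v)=\sum_{l=1}^{k-1}q_l(v)z^l-c_k(v)z^k.$$
Sampling and passing to midpoints multiplies each coefficient by a non-zero complex constant. Therefore
$$\zeta_\delta(v)_Y=\delta\,Dq(v)+O(\delta^2|v|)$$
for an invertible diagonal complex matrix $D$. A linear homotopy removes the term $\zeta_\delta(v)_{E'}$ and the error term, and $-D$ is homotopic to the identity. So $\Pi_\delta$ is homotopic to the suspension $\mathrm{id}_{E'}\oplus q$. $\Box$

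**Corollary 3.3.**

*(i) If $k\le n\le2k-2$, then $\sigma:\mathcal P_{n,k}\to\pi^s_{2(n-k)}$ is onto.*

*(ii) For $n\ge2$ and $p\ge1$, the Hopf loop on the standard lens space $S^{2n-1}/\mathbf Z_p$ is homotopic to infinitely many positive loops, no two of which are positively homotopic.*

**Proof:** In the range of (i), the map $\pi_{2n-3}(S^{2k-3})\to\pi^s_{2(n-k)}$ is onto by Freudenthal's theorem.

For (ii), take $k=n$. For each $d\equiv1\pmod p$, the map
$$(v_1,v')\mapsto\big(|v_1|(v_1/|v_1|)^d,\,v'\big)$$
has degree $d$ and commutes with the scalar action of $\mathbf Z_p$. Smooth it equivariantly to obtain $q$, and choose $\chi$ invariant. Then $\psi^\delta$ descends to the lens space, together with its homotopy through $\rho_{nt}$ to the Hopf loop. A positive homotopy on the lens space lifts to one on the sphere, so it preserves $d=\sigma(\psi^\delta)$. $\Box$

For example, the square of the Hopf map is the non-zero element of $\pi_2^s$. It gives two homotopic positive loops of index $3$ on $S^7$ that are not positively homotopic.

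**Proposition 3.4.** *The concatenation of $\varphi\in\mathcal P_{n,k}$ and $\varphi'\in\mathcal P_{n,k'}$ has $\sigma=0$. The semigroup $\pi_{1,pos}(G_2)$ is not finitely generated.*

**Proof:** By Proposition 2.5 we may use the top edge made of $\varphi^\eta$, the rotation from $R_{-\eta}$ to $R_\eta$, and $\varphi'^\eta$. Under these three pieces place the squares $\Gamma^\eta$, $R_{\beta s}U_s$ with $-\eta\le\beta\le\eta$, and $\Gamma'^\eta(s,t)U_s$. The middle continuation map goes from a sphere to a sphere of higher dimension, so the composite is null-homotopic.

The inclusion $U(2)\to G_2$ is a homotopy equivalence [El, EM], so every loop on $S^3$ has a framing. Each of the infinitely many classes with $\sigma\ne0$ is therefore indecomposable. $\Box$

**Remark 3.5.** Take $k=n\geq 2$ and $q(v)=(\bar v_1,v_2,\dots,v_{n-1})$. No cutoff is needed, and $\psi^\delta$ is a positive loop in $\mathrm{Sp}(2n)$ of Maslov index $n$ with $\sigma=-1$. It is not positively homotopic to the Hopf loop, even through contactomorphisms. So [Sl, Theorem 4.1] and [WZ, Theorem A] fail in this index.

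## 4 Positive Loops after Stabilization

The product $\varphi_t\times R_t$ on $\mathbf C^n\times\mathbf C^N$ is usually not smooth along $\{0\}\times\mathbf C^N$. We therefore begin by enlarging the class of paths.

**Definition 4.1.** A *generator* is a function $K(s,t,z)$ on $[0,1]\times[0,2\pi]\times W$ with the following properties:

* $K$, $\partial_tK$ and $\nabla_zK$ are continuous;
* $\nabla_zK$ is uniformly Lipschitz in $z$;
* for $t=0$ and $t=2\pi$, $K$ is a smooth family of quadratic forms.

Let $\Gamma(s,t)$ be the flow of $K$ in $s$, and put $\gamma_t=\Gamma(1,t)$. A *weak path* $L_t\gamma_t$ consists of a smooth path $L_t$ of linear symplectic maps together with a generator. A homotopy of weak paths is a continuous family of such data with a common Lipschitz bound.

The Hamiltonian of a weak path is defined by the composition rule and the formula
$$H(t,z)=\int_0^1\partial_tK\big(s,t,\Gamma(s,t)\gamma_t^{-1}z\big)\,ds,$$
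which gives the usual Hamiltonian of $\gamma_t$ when $K$ is smooth. Weak paths are closed under Cartesian products and under multiplication by linear paths on either side.

To smooth a generator, first subtract the linear interpolation in $t$ of its two end values. Convolve the remainder over the orthogonal group of $W$, and mollify it in $(s,t)$ after extending it oddly across $t=0,2\pi$. Then add back the subtracted term. This approximates $\nabla_zK$ and $\partial_tK$ uniformly on $S(W)$ and preserves the end values. It increases the Lipschitz bound by a factor of at most $3$.

By Gronwall's inequality, the maps and Hamiltonians are then approximated uniformly too. Positivity and admissibility are open under such approximation. Consequently, homotopies of positive or admissible weak paths can be smoothed. Moreover, two sufficiently fine smoothings of one weak path are joined by the segment between their generators.

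A framing of $\varphi\in\mathcal P_{n,k}$ supplies a generator, namely the Hamiltonian of $s\mapsto\Gamma(s,t)$. This makes $\varphi_t\times R_t$ a positive weak loop on $\mathbf C^n\times\mathbf C^N$. Its smoothing is the *stabilization*
$$\varphi^{(N)}\in\mathcal P_{n+N,\,k+N}.$$
Up to positive homotopy it depends only on the homotopy class of the framing, and $(\varphi^{(N)})^{(N')}=\varphi^{(N+N')}$.

The main theorem is the following.

**Theorem 4.2.** *Let $\varphi,\varphi'\in\mathcal P_{n,k}$ be given arbitrary framings. Then $\varphi^{(N)}$ and $\varphi'^{(N)}$ are positively homotopic for all sufficiently large $N$ if and only if $\sigma(\varphi)=\sigma(\varphi')$.*

One direction follows from the next lemma.

**Lemma 4.3.** $\sigma(\varphi^{(N)})=\sigma(\varphi)$.

**Proof:** Let $\tilde\Gamma$ be the flow of the smoothed generator. Then $(I\times R_{st})\tilde\Gamma(s,t)$ frames $\varphi^{(N)}$. The Lipschitz bound is uniform, so one value of $M$ serves for all fine smoothings.

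The associated functions converge uniformly on the unit sphere to $f_t(m)+Q_t(w)$. Here $f_t$ belongs to $\varphi$, and $Q_t$ belongs to the Hopf loop of $\mathbf C^N$. The positive space of $Q_t$ is constant. Join a trace for $f_t$ with the identity of the unit sphere in that space. The result is a trace for the limit, and hence for every sufficiently fine smoothing. $\Box$

The converse takes three steps. We first replace positive loops by admissible loops, then replace admissible paths of maps by admissible paths of functions, and finally classify the latter.

Close up $\varphi^\eta$ to the admissible free loop
$$\theta_t=R_{-b(t)}\,\varphi^\eta_{a(t)}.$$
Here $a$ increases from $0$ to $2\pi$ during $[0,\pi]$, with $a'>0$ on $(0,\pi)$, and $b$ increases from $0$ to $2\pi-2\eta$ during $[\pi,2\pi]$. Both are smooth, constant elsewhere, and flat at $0,\pi,2\pi$. In its second half, $\theta$ rotates backwards from $R_{-\eta}$ to $R_\eta$ without meeting the eigenvalue $1$.

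Let $\overline W$ be $W$ with the opposite complex structure and symplectic form. For $0\le\tau<1$, the linear map
$$(x,y)\mapsto(1-\tau^2)^{-1/2}(x-\tau y,\;y-\tau x)$$
of $W\oplus\overline W$ is symplectic. Hence the Hamiltonians
$$\frac{|x-\tau y|^2}{2(1-\tau^2)}\qquad\text{and}\qquad\frac{|y-\tau x|^2}{2(1-\tau^2)}$$
generate linear flows $\rho^1$ and $\rho^2$ of period $2\pi$. Define a speed by
$$p_\tau(t)=b'(t)\,\frac{1-\tau^4}{|e^{i(\eta+b(t))}-\tau^2|^2}+c_\tau,$$
where the constant $c_\tau$ is chosen so that $\int_0^{2\pi}p_\tau=2\pi$.

The fraction is the Poisson kernel, whose integral over the whole circle is $2\pi$. Here it is integrated only over $[\eta,2\pi-\eta]$. So $c_\tau>0$, and $c_\tau\to1$ as $\tau\to1$. Put $\nu(t)=\int_0^tp_\tau$. For a weak loop $\Theta$ on $W$, set
$$\Lambda^\tau(\Theta)_t=\rho^1_{\nu(t)}\,(\Theta_t\times I)\,\rho^2_{\nu(t)}.$$

**Lemma 4.4.**

*(i) For a compact family of admissible weak loops $\Theta$, all the loops $\Lambda^\tau(\Theta)$ are positive when $\tau$ is close to $1$.*

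*(ii) Let $W=\mathbf C^n\oplus W'$, and let $A$ be a unitary map of $W'$ without eigenvalue $1$. Then for every $\tau\in[0,1)$ the loop $\Lambda^\tau(\theta\times A)$ is positive. It is freely positively homotopic to $\varphi\times R$, with $N=2\dim_{\mathbf C}W-n$ new variables.*

**Proof:** At the point $\rho^1_{\nu(t)}(\Theta_tx,y)$, the Hamiltonian of $\Lambda^\tau(\Theta)$ is
$$p_\tau(t)\,\frac{|\Theta_tx-\tau y|^2+|y-\tau x|^2}{2(1-\tau^2)}+H_\Theta(t,\Theta_tx).\tag{3}$$
Suppose (3) is non-positive at unit vectors $(x,y)$ for a sequence $\tau\to1$. A limit point then satisfies $\Theta_tx=y=x\neq0$ and $H_\Theta(t,x)\le0$. This contradicts admissibility and proves (i).

In (ii), the expression (3) is a sum over the two summands of $W$. The term for $W'$ is positive definite because $A$ is unitary and $\tau<1$. For $0<t<\pi$ the term for $\mathbf C^n$ is positive because $H_\theta>0$. At the remaining times, $\theta_t=R_{-\beta}$ with $\beta=\eta+b(t)$, or with $\beta=-\eta$ at $t=0$, and $H_\theta=-\frac12b'|x|^2$. Since
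$$\min_y\big(|e^{-i\beta}x-\tau y|^2+|y-\tau x|^2\big)=\frac{|e^{i\beta}-\tau^2|^2}{1+\tau^2}\,|x|^2,$$
this term is positive by the choice of $p_\tau$.

We may therefore deform $\tau$ to $0$, where the loop becomes
$$\big(R_{\nu-b}\,\varphi^\eta_a\big)\times AR_\nu\times R_\nu$$
and $(\nu-b)'=c_0>0$. Deform the functions $(\nu-b,\,a,\,\nu)$ linearly to $(\eta t/\pi,\,t,\,t)$. This is a positive homotopy to $R_\eta\varphi_t\times AR_t\times R_t$. Finally, deform the constant factors $R_\eta$ and $A$ to $I$. $\Box$

Now take $W=(\mathbf C^n)^M\oplus\mathbf C^d$. Extend $T$ by the scalar $-i$ on $\mathbf C^d$, and extend $B$ by $|w|^2$, so that $T^{-1}=g_B$ still holds. Let $f_t$ be the path (2) for $\varphi$, with this extended $B$. The new directions are negative, so $c(f)=\sigma(\varphi)$.

**Lemma 4.5.** *For $M$ large there is a smooth admissible path of functions $\tilde f_t$ on $W$, with the same endpoints and continuation map as $f_t$, that has the following property. For a suitable $A$ and any $0<\lambda\le1$, the path $\varphi^\eta\times A$ is homotopic to $g_{\lambda\tilde f_t}$ through admissible weak paths. The map $A$ and the motion of the endpoints depend only on $U_s,\eta,M,d$ and $\lambda$.*

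**Proof:** A path $g_{F_t}$ is always given the generator of the square $g_{sF_t}$. For $\varphi^\eta$ we use the generator $K$ of $\Gamma^\eta$. Moving the rotation from the linear factor into the generator is a homotopy that does not change the top edge.

*First deformation.* The fixed space of $T$ is $\ell\otimes\mathbf C^n$, where $\ell\subset\mathbf C^M$ is the diagonal line. Rotate $\ell$ along a shortest arc to the first coordinate axis. Conjugating $T$ by these rotations gives unitary maps $T_r$, running from $T$ to a map of the form $I\times A$. Their fixed spaces $\ell_r\otimes\mathbf C^n$ project isomorphically to the first factor $\mathbf C^n$.

Suppose $x$ is a fixed point of $T_r(\varphi^\eta_t\times I)$, and put $y=(\varphi^\eta_t\times I)x$. Then $(T_r-I)y=x-y$ lies in the first factor. It is also orthogonal to $\ell_r\otimes\mathbf C^n$, so it vanishes. Hence $x\in\ell_r\otimes\mathbf C^n$, and its first component is a non-zero fixed point of $\varphi_t^\eta$. All these paths are therefore admissible, and we reach $T(\varphi^\eta\times I)$.

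*Second deformation.* The path $\varphi^\eta\times I$ is the product $g_1\times\dots\times g_M\times I$ for the subdivision $s_1=\dots=s_M=1$. Move this subdivision linearly to $s_j=j/M$, using the generator
$$\sum_j(s_j-s_{j-1})\,K\big(s_{j-1}+s(s_j-s_{j-1}),\,t,\,x_j\big).$$
The composite $g_M\cdots g_1=\varphi^\eta$ stays constant, so admissibility is preserved.

At the end, the gradient of the generator has Lipschitz constant $O(1/M)$. Smooth the generator. Its flow then has the form $g_{F(s,t)}$ with $F$ smooth and $\|D^2F\|<1$. Put $F_t=F(1,t)$ and $\tilde f_t=F_t-B$. This path is admissible by (1). It has the same endpoints as $f_t$ and is uniformly close to it, so the two continuation maps agree. Deforming $F(s,t)$ linearly to $sF_t$ brings us to the path $g_B^{-1}g_{F_t}$.

*Third deformation.* Consider
$$g_{(1-\mu)B}^{-1}\;g_{F_t-\mu B},\qquad0\le\mu\le1.$$
These maps are defined because $B$ is Hermitian. Their fixed points correspond to the critical points of $\tilde f_t$, and the Hamiltonian there is $\partial_t\tilde f_t$. So the paths are admissible, and they end at $g_{\tilde f_t}$. The same argument applies to $g_{\lambda\tilde f_t}$ as $\lambda$ decreases from $1$.

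At $t=0$ and $t=2\pi$, every stage of the construction involves only the sides of $\Gamma^\eta$. $\Box$

The proof of the last lemma is given in Section 5.

**Lemma 4.6.** *Let $f$ and $f'$ be smooth admissible paths of functions on $W$ with the same Hermitian endpoints. Suppose that $2\dim_{\mathbf R}W_0+2<\dim_{\mathbf R}W$ and that their continuation maps are homotopic. Then $f$ and $f'$ are homotopic through smooth admissible paths with fixed endpoints.*

**Proof of Theorem 4.2:** Necessity is Lemma 4.3 together with Proposition 2.5.

Suppose $\sigma(\varphi)=\sigma(\varphi')$. Unitary loops of equal index are homotopic, so we may deform the framings until they have the same side $U_s$. Choose a common $\eta$. Choose $M$ large enough for Lemma 4.5, and so large that the continuation maps lie in the stable range. These maps are then homotopic. Finally, choose $d$ large enough for Lemma 4.6.

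Lemma 4.6 gives a homotopy $\tilde f^r$ from $\tilde f$ to $\tilde f'$. For small $\lambda$, the maps $g_{\lambda\tilde f^r_t}$ are defined and form admissible paths. Combining this with Lemma 4.5 gives a homotopy of admissible weak paths from $\varphi^\eta\times A$ to $\varphi'^\eta\times A$.

During this homotopy the endpoints travel out along linear paths without eigenvalue $1$, and then return along the same paths. Insert these endpoint tracks before and after the second half of $\theta\times A$. On that half, keep the generator constant in $t$ and put the motion in the linear factor. We obtain a homotopy of admissible weak loops from $\theta\times A$ to $\theta'\times A$.

Apply $\Lambda^\tau$ with $\tau$ close to $1$. By Lemma 4.4, the weak loops $\varphi\times R$ and $\varphi'\times R$ are positively homotopic for $N=2(nM+d)-n$. Multiplying the homotopy by further Hopf factors covers every larger $N$. Smoothing completes the proof. $\Box$

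**Corollary 4.7.**

*(i) If $k>n$, any two loops in $\mathcal P_{n,k}$ have positively homotopic stabilizations.*

*(ii) Any two contractible positive loops on $S^3$ have positively homotopic stabilizations.*

*(iii) Fix $j\ge0$. Modulo positive homotopy and stabilization, the loops in $\bigcup_n\mathcal P_{n,n-j}$ are in bijection with $\pi^s_{2j}$. Every class contains one of the loops $\psi^\delta$ of Section 3.*

**Proof:** Negative stems vanish, and $\pi_4^s=0$. This gives (i) and (ii). Part (iii) combines Theorem 4.2, Lemma 4.3 and Corollary 3.3(i). $\Box$

Part (ii) answers, for $S^3$, the stabilized form of the question of Hedicke and Shelukhin.

## 5 Technical Proofs

We now prove the two lemmas that were postponed.

**Lemma 2.4.** *Let $\varphi^r$ be a homotopy of based loops with $\varphi^0$ and $\varphi^1$ unitary. For $M$ large and $\eta$ small, the continuation map of $r\mapsto f^r_\eta$ has degree $+1$.*

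**Proof:** Fix $x\neq0$, and let $z_r$ be the critical point of $f^r_0$ given by the orbit of $x$. Then $f^r_0(z_r)=0$. All entries of $z_r$ are non-zero, so $f^r_0$ is smooth near $z_r$. Its quadratic part there is the form (2) for the linear loop $d\varphi^r_t(x)$. This form has a kernel of dimension exactly $2n$, so its positive spaces $P_r$ form a vector bundle over $[0,1]$.

For small $\varepsilon$, the spheres $z_r+\varepsilon S(P_r)$ lie in $\{f^r_0>0\}$. For sufficiently small $\eta$ they therefore lie in $\{f^r_\eta>0\}$.

At $r=0$ and $r=1$, the function $f^r_0$ is Hermitian and has $z_r$ in its kernel. The form $f^r_\eta$ decreases strictly with $\eta$, so $P_r$ is a maximal positive subspace for it. Sliding $z_r$ to $0$ identifies our sphere with $S(P_r)$. A trivialization of the bundle thus turns these spheres into a trace. The degree is $+1$ precisely when the bundle carries the complex orientation of $P_0$ to that of $P_1$.

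By polar decomposition, the path of linear loops $d\varphi^r(x)$ is homotopic, with fixed endpoints, to a path of unitary loops. Take $M$ large enough for this whole homotopy, so that the bundle extends over it. Along the unitary path the bundle is complex, and hence the orientations agree. $\Box$

**Lemma 4.6.** *Let $f$ and $f'$ be smooth admissible paths with the same Hermitian endpoints $Q_0,Q_1$. If $2\dim_{\mathbf R}W_0+2<\dim_{\mathbf R}W$ and the continuation maps are homotopic, then $f$ and $f'$ are homotopic through smooth admissible paths with fixed endpoints.*

**Proof:** Choose coordinates in which $Q_0=|z_+|^2-|z_-|^2$, with $z_+\in W_0$. An *isotopy* will mean a smooth path $h_u$, $0\le u\le1$, of homogeneous diffeomorphisms starting at $I$. Call it *good* if $Q_1\circ h_1>0$ on $S(W_0)$, and *increasing* if $Q_1\circ h_1>Q_0$. Increasing isotopies are good.

An increasing isotopy determines an admissible path $\Phi(h)$. It runs linearly from $Q_0$ to $Q_1\circ h_1$, and then to $Q_1$ through the functions $Q_1\circ h_1\circ h_u^{-1}$, which have no critical points. We reparametrize it to be stationary at the junction.

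*Reduction to isotopies.* Let $h$ be the flow in the proof of Lemma 2.2. Then $k_t=f_t\circ h_t$ increases strictly from $Q_0$ to $Q_1\circ h_1$, and $f_t=k_t\circ h_t^{-1}$.

Consider the paths $k_{\alpha(t)}\circ h_{\beta(t)}^{-1}$. At a critical point, the time derivative is $\alpha'\,\partial_\alpha k$. So these paths remain admissible as $(\alpha,\beta)$ is deformed linearly from the diagonal of the unit square to the path that first increases $\alpha$ and then $\beta$. Strictly increasing paths with given endpoints form a convex set. Hence $f$ is homotopic to $\Phi(h)$, and in the same way $f'$ is homotopic to $\Phi(h')$. It remains to join $h$ to $h'$ through increasing isotopies.

*Joining them through good isotopies.* Goodness depends only on the induced isotopy of $S(W)$, and the radial factors can be interpolated linearly. So we work on the sphere.

The restrictions of $h_u$ and $h'_u$ to $S(W_0)$ both start at the inclusion. They end at maps into $\{Q_1>0\}$ that are homotopic there, by hypothesis. Together with such a homotopy and the constant inclusion, they give a map
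$$S(W_0)\times\partial([0,1]^2)\to S(W).$$
This map extends over $S(W_0)\times[0,1]^2$ for dimension reasons. By the dimension hypothesis and general position, we may perturb the extension to a two-parameter family of embeddings, keeping the three prescribed sides fixed. The fourth side stays in the open set $\{Q_1>0\}$.

Extend the $u$-derivatives of these embeddings to vector fields on $S(W)$, agreeing at $r=0$ and $r=1$ with those of $h$ and $h'$. Integrating gives good isotopies $h^r$ that join $h$ to $h'$.

*Making them increasing.* By compactness there are constants $c,c'>0$ with
$$Q_1\circ h^r_1\ge c|z_+|^2-c'|z_-|^2$$
for all $r$. Put $D_C(z)=(Cz_+,\,z_-/C)$. For large $C$, every isotopy $h^r_u\circ D_{C^u}$ is increasing.

Moreover, $Q_0\circ D_C\ge Q_0$ for all $C\ge1$. So $h_u\circ D_{C^u}$ and $h'_u\circ D_{C^u}$ are increasing for every $C\ge1$. We first raise $C$, then vary $r$, and finally lower $C$ to $1$. This joins $h$ to $h'$ through increasing isotopies. $\Box$
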